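\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\title{Integrality of Gopakumar--Vafa type cycles of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\vir}{\mathrm{vir}}
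\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\GV}{\mathrm{GV}}
\newcommand{\bGW}{\mathbf{GW}}
\newcommand{\bGV}{\mathbf{GV}}
\newcommand{\bQK}{\mathbf{QK}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\begin{abstract}
We lift the genus zero Gopakumar--Vafa type invariants of a smooth projective variety to a rational cycle class on its Chow variety. For every prime $p$, this class is $p$-integral away from the curves that contain $p$ times a rational curve violating semi-positivity, and this locus cannot be omitted. On a semi-positive variety it is therefore the class of an algebraic cycle with integer coefficients. The same holds in every genus, up to an explicit factor that depends only on the genus. The proof combines Kawasaki's Riemann--Roch formula with an algebraic perturbation of the virtual structure sheaf.
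\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth projective variety $X$ of dimension $m$ over $\CC$ and a nonzero effective class $\beta\in H_2(X,\ZZ)$. For $\gamma_1,\dots,\gamma_n\in H^*(X,\ZZ)$, the Gromov--Witten invariant
\[
\GW_{g,\beta}(\gamma_1,\dots,\gamma_n):=\int_{[\M_{g,n}(X,\beta)]^{\vir}}\prod_{i=1}^n\ev_i^*(\gamma_i)
\]
is a rational number, whose denominator comes from automorphisms of stable maps.

On Calabi--Yau threefolds, the denominators are accounted for by the formulas of Aspinwall--Morrison \cite{AM,Voisin} and Gopakumar--Vafa \cite{GV}. Klemm and Pandharipande \cite{KP} proposed a genus zero formula in all dimensions, and Ionel and Parker \cite[Theorem~9.2]{IP} proved by symplectic methods that it produces integers when $X$ is semi-positive. Chou \cite{Chou} approached this theorem through quantum $K$-theory, for insertions of even degree. In genus one, Karpov and Thimm \cite{KT} have recently proved the conjecture of \cite{KP} for Calabi--Yau fourfolds. See \cite{PZ} for fivefolds and for the difficulties in higher dimensions and in the Fano case.

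These are statements about numbers, and all of them assume semi-positivity. Here we work with algebraic cycles and with arbitrary $X$. Put
\[
\cM_{g,\beta}:=\M_{g,0}(X,\beta),\qquad d(\beta):=\vdim\cM_{g,\beta}=(m-3)(1-g)-K_X\cdot\beta .
\]
Let $\pi$ send a stable map $f:C\to X$ to the Chow point of the cycle $f_*[C]$, and let $\Ch_{g,\beta}$ be the image of $\cM_{g,\beta}$ in the Chow variety. Set
\[
\bGW_{g,\beta}:=\pi_*[\cM_{g,\beta}]^{\vir}\in A_{d(\beta)}(\Ch_{g,\beta})_{\QQ}.
\]
Curves of genus $g\le1$ have covers of every degree with the same genus, so multiplication of cycles by $r$ gives maps $[r]:\Ch_{g,\beta}\to\Ch_{g,r\beta}$. We define the \emph{Gopakumar--Vafa type cycle} $\bGV_{g,\beta}$ by removing these covers. There are two cases.
\begin{itemize}
\item If $g\le 1$ and $K_X\cdot\beta=0$, then, with $\sigma(r)=\sum_{k|r}k$,
\begin{equation}\label{eqn:def}
\bGW_{0,\beta}=\sum_{r\beta'=\beta}\frac{1}{r^3}[r]_*\bGV_{0,\beta'},\qquad
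\bGW_{1,\beta}=\sum_{r\beta'=\beta}\frac{\sigma(r)}{r}[r]_*\bGV_{1,\beta'} .
\end{equation}
\item Otherwise, $\bGV_{g,\beta}:=\bGW_{g,\beta}$.
\end{itemize}
The numbers $\GV_{g,\beta}(\gamma_1,\dots,\gamma_n)$ are defined by the same rules with $r^n$ in place of $[r]_*$. For $g=0$ they are the invariants of \cite{KP,IP,Chou}.

We call a class $\beta'$ \emph{bad} if $\cM_{0,\beta'}\neq\emptyset$ and
\[
3-m\le -K_X\cdot\beta'<0 ,
\]
and we call $X$ \emph{semi-positive} if it has no bad class. This is the case if $-K_X$ is nef, if $m\le3$, or if $X$ is semi-positive in the symplectic sense. For a prime $p$, let $N_p\subset\Ch_{g,\beta}$ be the closed set of cycles of the form
\[
pz'+z'',\qquad z'\in\Ch_{0,\beta'}\ \text{with $\beta'$ bad},\quad z''\ge0 .
\]
A rational cycle class is \emph{$p$-integral} if it is the class of a cycle with coefficients in $\Zp$. Finally, let
\[
D_g:=\prod_p p^{\sum_{k\ge0}\lfloor 2g/(p^k(p-1))\rfloor}
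\]
be Minkowski's bound for finite subgroups of $\mathrm{GL}_{2g}(\QQ)$. Thus $D_0=1$, $D_1=24$ and $D_2=5760$.

\begin{theorem}\label{Theorem}
For every smooth projective variety $X$, every $g\ge0$, every $\beta\neq0$ and every prime $p$, the restriction of $D_g\,\bGV_{g,\beta}$ to $\Ch_{g,\beta}\setminus N_p$ is $p$-integral.

In particular, if $X$ is semi-positive, then $D_g\,\bGV_{g,\beta}$ is the class of an algebraic cycle with integer coefficients.
\end{theorem}

\begin{corollary}\label{Corollary}
Let $\gamma_1,\dots,\gamma_n\in H^*(X,\ZZ)$ have arbitrary degrees.
\begin{enumerate}
\item A prime $p$ can divide the denominator of $D_g\,\GV_{g,\beta}(\gamma_1,\dots,\gamma_n)$ only if $\beta-p\beta'$ is effective or zero for some bad class $\beta'$.
\item If $X$ is semi-positive, then $D_g\,\GV_{g,\beta}(\gamma_1,\dots,\gamma_n)$ is the integral of $\gamma_1\times\dots\times\gamma_n$ over an algebraic cycle on $X^n$ with integer coefficients, which does not depend on the $\gamma_i$.
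\end{enumerate}
\end{corollary}

For $g=0$, either part contains the theorem of Ionel--Parker and Chou. Part (2) is the integral Hodge conjecture, modulo torsion, for Gopakumar--Vafa classes. For example, it shows that the small quantum product of a semi-positive variety preserves the lattice spanned by classes of subvarieties. Symplectic arguments, including the construction of Ruan--Tian \cite{RT} in higher genus, perturb the Cauchy--Riemann equation and do not produce algebraic cycles. The argument of \cite{Chou} lifts the $\gamma_i$ to topological $K$-theory. This is possible when $H^*(X,\ZZ)$ is torsion free, but in general the Atiyah--Hirzebruch differentials obstruct it. We use no such lift.

The locus $N_p$ is needed for every $p$, and the constants $D_1$ and $D_2$ are optimal, as is the power of $2$ in every $D_g$. We do not compute the fractional part of $\bGV_{g,\beta}$ along $N_p$, or the contributions of lower genus curves that cause the factor $D_g$. We also do not know whether the odd part of $D_g$ is optimal for $g\ge3$.

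In Section~\ref{sec:K}, we write the virtual structure sheaf of a Deligne--Mumford stack as a class with support of the expected dimension plus terms coming from fixed loci. This is an algebraic counterpart of the perturbations of Fukaya--Ono \cite{FO}, Parker \cite{Parker} and Bai--Xu \cite{BX}. In Section~\ref{sec:proof}, we apply it to stable maps and compute the leading term of the resulting class by Kawasaki's formula, following the strategy of \cite{Chou}, which builds on \cite{GT}. Curve counts on the Chow variety appear, for instance, in \cite{MT,Pardon}. Section~\ref{sec:examples} contains the examples.

\section{$K$-theory of Deligne--Mumford stacks}\label{sec:K}

From now on we fix a prime $p$. In this section, all stacks are quasi-projective Deligne--Mumford stacks over $\CC$ in the sense of \cite{Kresch}, that is, locally closed substacks of smooth proper Deligne--Mumford stacks with projective coarse space. On such a stack, every coherent sheaf is a quotient of a vector bundle. We write $K^0$ and $G_0$ for the Grothendieck groups of vector bundles and of coherent sheaves; they agree on smooth stacks. We use the localization sequence, the projective bundle formula, and the invariance of $G_0$ under affine bundles \cite{Thomason}.

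\subsection{Kawasaki's formula and fixed loci}
The connected components $\cM_i$ of the inertia stack $I\cM$ are the \emph{Kawasaki strata}. We call $\cM_i$ a \emph{$p$-stratum} if its tautological automorphism has order $p^k$ with $k\ge0$. For a bundle $F$, let $\Tr F=\sum_\lambda\lambda F_\lambda$, where the $F_\lambda$ are the eigenbundles on $I\cM$.

By \cite{Toen,EG}, there is an isomorphism
\[
\tau:G_0(\cM)_{\CC}\longrightarrow A_*(I\cM)_{\CC}
\]
which commutes with proper push-forward and satisfies $\tau(F\cdot x)=\ch(\Tr F)\cap\tau(x)$. For schemes it is the Baum--Fulton--MacPherson map. So if a sheaf on a scheme has support of dimension at most $d$, then the $d$-dimensional part $\tau_d$ of its image is its $d$-dimensional cycle. If $\cM$ has a perfect obstruction theory, then its virtual structure sheaf \cite{Lee} satisfies the virtual Kawasaki formula \cite{Tonita,RS}
\begin{equation}\label{eqn:Kawasaki}
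\tau(\cO^{\vir})=\sum_i\frac{\td(T^{\vir}_{\cM_i})}{\ch(\Tr\Lambda^*N_i^*)}\cap[\cM_i]^{\vir},
\end{equation}
where $N_i$ is the moving part of the virtual tangent bundle.

We also need noncyclic groups. Let $S\cM$ be the stack of pairs $(x,P)$, where $x$ is an object of $\cM$ and $P\subset\Aut(x)$ is a $p$-group, possibly trivial. Its connected components are the \emph{fixed loci}. Locally,
\[
\cM=[V/G],\qquad S\cM=\bigsqcup_{P}\,[V^P/N_G(P)],
\]
where $P$ runs over the conjugacy classes of $p$-subgroups of $G$. Hence $\iota:S\cM\to\cM$ is representable, finite and unramified, and $S\cM$ is smooth if $\cM$ is. The $P$-invariant part of a perfect obstruction theory on $\cM$ is a perfect obstruction theory on $S\cM$, by the argument of \cite[Proposition~1]{GP}. If $Z$ is a fixed locus, then the maps
\begin{equation}\label{eqn:iterate}
(x,P,Q)\mapsto(x,PQ),\qquad (x,P,h)\mapsto(x,\langle P,h\rangle)
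\end{equation}
from $SZ$, and from the $p$-strata of $Z$, to $S\cM$ are finite \'etale and respect the obstruction theories.

\subsection{The projector onto the $p$-strata}
The following use of a Sylow subgroup is familiar from Gabber's alterations.

\begin{lemma}\label{lemma_Sylow}
Let $\cY$ be smooth and connected. There is a projective representable morphism $\rho:\widetilde\cY\to\cY$, generically finite of degree prime to $p$, such that $\widetilde\cY$ is smooth of pure dimension $\dim\cY$ and its stabilizers are $p$-groups. Moreover, some multiple $e$ of $\rho_*\cO$ in the ring $K^0(\cY)\otimes\Zp$ has $\ch(\Tr e)=1$ on the $p$-strata and $\ch(\Tr e)=0$ on all other strata.
\end{lemma}

\begin{proof}
Choose a finite surjection $\Sigma\to\cY$ from a normal variety \cite[Proposition~2.6]{Vistoli}, say of degree $n$. Where it is \'etale, the orderings of its fibres form an $S_n$-torsor. Let $\Sigma'$ be the normalization of $\cY$ in this torsor. It is finite over $\Sigma$, so it is a scheme. Let $P\subset S_n$ be a Sylow $p$-subgroup, and let $\cY'$ be the relative spectrum over $\cY$ of the $P$-invariants of $\cO_{\Sigma'}$. It has degree $[S_n:P]$.

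For $y\in\cY$, the group $\Aut(y)$ acts freely on the points of the fibre $\Sigma'_y$ and commutes with $P$. A point of $\cY'_y$ is a $P$-orbit, and its stabilizer acts freely on that orbit, so it is a $p$-group. We take for $\widetilde\cY$ a functorial resolution of $\cY'$.

Put $\nu=\rho_*\cO\in K^0(\cY)$. Since $\tau$ commutes with $\rho_*$, the class $\ch(\Tr\nu)$ vanishes outside the $p$-strata. On a $p$-stratum it is a nilpotent class plus a number $\lambda\in\ZZ[\zeta]$, where $\zeta\ne1$ is a root of unity of $p$-power order and $\lambda\equiv\rk\nu \pmod{1-\zeta}$. The norm of $\lambda$ is therefore prime to $p$. Let $\chi$ be a high power of the product of the minimal polynomials of these numbers. Then $e=1-\chi(\nu)/\chi(0)$ has the required properties.
\end{proof}

For an arbitrary $\cM$, we restrict $e$ from a smooth ambient stack. Under $\tau$, multiplication by $e$ becomes the projection onto the $p$-strata. As an operator on $G_0(\cM)_\QQ$, it is thus independent of all choices and commutes with representable proper push-forward. Any morphism $\varphi$ sends $p$-strata to $p$-strata, so
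\begin{equation}\label{eqn:e}
e\cdot\varphi^*e=e
\end{equation}
as operators.

\subsection{The dimension filtration}
Let $\Fil_k\subset G_0(\cM)$ be generated by the sheaves with support of dimension at most $k$. Given an embedding of the coarse space in $\PP^a$, let $j:\cM_J\to\cM$ be the pull-back of Jouanolou's affine bundle
\[
J=\{(x,\xi)\in\PP^a\times\check\PP^a:\xi(x)\ne0\}\longrightarrow\PP^a .
\]
The variety $J$ is affine. So if $\cM$ is projective, then $\cM_J$ has affine coarse space.

\begin{lemma}\label{lemma_filtration}
Let $L$ be a line bundle pulled back from the coarse space of $\cM$.
\begin{enumerate}
\item $(1-L)\Fil_k\subset\Fil_{k-1}$.
\item For a section $t$ of $L$, the Gysin map $G_0(\cM)\to G_0(\{t=0\})$ sends $\Fil_k$ to $\Fil_{k-1}$.
\item The isomorphism $j^*:G_0(\cM)\to G_0(\cM_J)$ maps $\Fil_k$ onto $\Fil_{k+a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $L$ is very ample on the coarse space, then a general section $t$ is a nonzerodivisor on a given sheaf $\mathcal F$, and $(1-L^{-1})[\mathcal F]=[\mathcal F/t\mathcal F]$. Any $L$ is a difference of two such bundles.

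(2) After filtering the sheaf, we may assume that $t$ acts injectively or by zero. The first case is clear, and the second follows from (1).

(3) Extend $x\in\Fil_{k+a}$ to a class $\bar x\in\Fil_{k+a}$ on $\cM\times\check\PP^a$. Write $\bar x=\sum_{i=0}^ah^iy_i$ with $h=1-\cO_{\check\PP^a}(-1)$ and $y_i\in G_0(\cM)$. The push-forward of $h^{a-i}\bar x$ is $y_0+\dots+y_i$, so $y_i\in\Fil_{k+i}$ by (1). On $\cM_J$ we have $h=1-\cO_{\PP^a}(1)$. Hence $x=j^*\sum_i(1-\cO_{\PP^a}(1))^iy_i$ lies in $j^*\Fil_k$.
\end{proof}

\subsection{$\cO^{\vir}$ as a sum over fixed loci}
Let $\cM$ be projective, with a perfect obstruction theory of virtual dimension $d$. We first present $\cM_J$ as a zero locus.

\begin{lemma}\label{lemma_chart}
There are a smooth projective stack $\cW\supset\cM$, an open substack $\cY$ of a vector bundle over $\cW_J$, and a section $s$ of a vector bundle $E$ on $\cY$ with zero locus $\cM_J$, such that $\dim\cY-\rk E=d+a$ and the Koszul complex of $s$ has class $j^*\cO^{\vir}_{\cM}$. The section $s$ of $E^P$ on $S\cY$ has the same properties with respect to the fixed loci of $\cM$.
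\end{lemma}

\begin{proof}
Embed $\cM$ in a smooth projective $\cW$, with ideal $I$. As in \cite{GP}, represent the obstruction theory by a map of complexes
\[
[E_1^\vee\to E_0^\vee]\longrightarrow[I/I^2\to\Omega_\cW|_\cM].
\]
After replacing $\cW$ by a Grassmann bundle over it, we may assume that $E_0$ and $E_1$ extend to $\cW$. The sequence
\[
E_1^\vee\longrightarrow E_0^\vee\oplus I/I^2\longrightarrow\Omega_\cW|_\cM\longrightarrow0
\]
is exact. By definition, $\cO^{\vir}$ is the intersection of the zero section of $E_1$ with the cone $C^{\vir}=(C_{\cM/\cW}\times_\cM E_0)/T_\cW\subset E_1$.

Pull everything back to $\cW_J$, and let $I'$ be the ideal of $\cM_J$ in the total space of $E_0$. The middle term of the sequence becomes $I'/I'^2$. The coarse spaces are now affine, so vector bundles are projective objects. We can therefore split the last map and lift the resulting surjection $E_1^\vee\oplus\Omega_\cW\to I'/I'^2$ to $I'$. This gives a section $s$ of $E=E_1\oplus T_\cW$, which cuts out $\cM_J$ in an open neighbourhood $\cY$. The normal cone of $\cM_J$ in $\cY$ is the pull-back of $C^{\vir}\times_\cM T_\cW\subset E$, so the Koszul class is $j^*\cO^{\vir}$. The last assertion follows by taking $P$-invariants.
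\end{proof}

\begin{proposition}\label{prop_decomposition}
In $G_0(\cM)_\QQ$, the class $e\,\cO^{\vir}_\cM$ is a $\Zp$-linear combination of elements of $\Fil_d$ and of classes
\[
\iota_*(F\cdot e\,\cO_Z^{\vir}),\qquad F\in K^0(Z),
\]
where $Z$ runs over the fixed loci with $\vdim Z>d$.
\end{proposition}

\begin{proof}
Take $(\cY,E,s)$ from Lemma~\ref{lemma_chart} and put $d'=d+a$. For a fixed locus $T$ of $\cY$ with group $P$, let $\kappa_T$ be the Koszul class of the section $s$ of $E^P$, and let $d_T=\dim T-\rk E^P$. Let $\mathcal L\subset G_0(\cM_J)_\QQ$ be the $\Zp$-span of $\Fil_{d'}$ and of the classes $\iota_*(eF\kappa_T)$ with $F\in K^0(T)$ and $d_T>d'$. It is stable under $e$. We claim that
\begin{equation}\label{eqn:claim}
\iota_*(eF\kappa_T)\in\mathcal L\qquad\text{for all $T$ and all $F\in K^0(T)$}.
\end{equation}
The stack $S\cY$ is open in a vector bundle over $(S\cW)_J$, so every $F$ is pulled back from $S\cW$. By Lemma~\ref{lemma_filtration}(3), the case $P=1$ of \eqref{eqn:claim} therefore implies the proposition.

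We prove \eqref{eqn:claim} by descending induction on $|P|$. We may assume that $d_T\le d'$. Apply Lemma~\ref{lemma_Sylow} to get $\rho:\widetilde T\to T$, and let $\tilde\kappa$ be the Koszul class of the section $\rho^*s$ of $E'=\rho^*E^P$. By the projection formula,
\begin{equation}\label{eqn:projection}
eF\kappa_T=\rho_*(\widetilde F\tilde\kappa)\qquad\text{for some }\widetilde F\in K^0(\widetilde T)\otimes\Zp .
\end{equation}

Choose an ample line bundle $L$ on the coarse space of $\widetilde T$ and a surjection from $R=(L^{-1})^{\oplus N}$ onto the push-forward of $E'$. This push-forward is exact, so the induced map $u:R\to E'$ has image $(E'_y)^{\Aut(y)}$ at every point $y\in\widetilde T$. In the total space of $R$ over $\widetilde T$, consider the zero locus
\[
\cV=\{(y,v):u(v)=\rho^*s(y)\}
\]
and its Koszul class $\kappa_\cV\in G_0(\cV)$. Then $\tilde\kappa=0^!\kappa_\cV$, where $0$ is the zero section of $R$.

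Let $\widetilde T_k$ be the reduced locus where the stabilizer has order $k$. It is identified with an open part of the union of those fixed loci $W$ of $\widetilde T$ whose group $Q$ has order $k$. On $R|_W$, the section $u-\rho^*s$ takes values in $(E')^Q$; let $\kappa'_W$ be its Koszul class as a section of this subbundle. Over $\widetilde T_k$, the map $u:R\to(E')^Q$ is surjective. Hence the part $\cV_k$ of $\cV$ over $\widetilde T_k$ is an affine bundle of rank $N-\rk(E')^Q$, and $\kappa'_W$ restricts to its structure sheaf. So $G_0(\cV_k)$ is generated by the restrictions of the classes $F'\kappa'_W$ with $F'\in K^0(W)$. The images of these classes in $G_0(\cV)$ are supported where the stabilizer has order at least $k$.

If $Q\subset P$ on $W$, then $(E')^Q=E'$, and the corresponding part of $\cV_k$ has dimension at most $d_T+N\le d'+N$. There we use instead extensions of coherent sheaves to the closure. The localization sequences now show that $G_0(\cV)$ is generated by $\Fil_{d'+N}$ and by the images of the classes $F'\kappa'_W$ with $Q\not\subset P$.

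Express $\kappa_\cV$ in these generators and apply $0^!$. By Lemma~\ref{lemma_filtration}(2), $\Fil_{d'+N}$ is sent to $\Fil_{d'}$. If $Q\not\subset P$, then \eqref{eqn:iterate} gives a proper map from $W$ to a fixed locus $T'$ of $\cY$ with the larger group $PQ$, and $0^!\kappa'_W$ is the pull-back of $\kappa_{T'}$. Since $T'$ is smooth, the push-forward of $\widetilde FF'\,0^!\kappa'_W$ has the form $F''\kappa_{T'}$ with $F''\in K^0(T')\otimes\Zp$. We substitute this into \eqref{eqn:projection} and multiply by $e$. The induction hypothesis then gives \eqref{eqn:claim}.
\end{proof}

\section{Proof of Theorem~\ref{Theorem}}\label{sec:proof}

Write $d=d(\beta)$ and $U=\Ch_{g,\beta}\setminus N_p$. In Section~\ref{sec:3.1}, we describe the fixed loci of a cover of $\cM_{g,\beta}$. In Section~\ref{sec:3.2}, we construct a $p$-integral class on $U$ and express it through Gromov--Witten cycles. The theorem follows by inverting these relations.

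\subsection{Fixed loci of stable maps}\label{sec:3.1}
For $g=0$, put $\cM'=\cM_{0,\beta}$ and $D=1$. For $g\ge1$, put
\[
\cM'=\widetilde B\times_B\cM_{g,\beta},
\]
where $\widetilde B\to B$ is the following generically finite morphism from a smooth projective scheme, and let $D$ be its degree.
\begin{itemize}
\item For $g=1$, let $B=\PP(4,6)$. The map to $B$ is given by the Hodge line and the Weierstrass coefficients of the Jacobian. Let $\widetilde B=\PP^1$ with $(x,y)\mapsto(x^4,y^6)$, so that $D=24$.
\item For $g\ge2$, let $B=\M_g$. For an odd prime $l$, the normalization of $B$ in the space of smooth curves with symplectic level $l$ structure is a projective scheme \cite{Deligne}. Let $\widetilde B$ be a resolution of it, so that $D=l^{g^2}\prod_{i=1}^g(l^{2i}-1)$. We take $l=3$ if $p=2$, and otherwise we take $l$ to generate $(\ZZ/p^2)^\times$.
\end{itemize}
In the second case, $v_p(l^{2i}-1)$ equals $3+v_2(i)$ for $p=2$. For odd $p$, it equals $1+v_p(i)$ if $p-1$ divides $2i$, and zero otherwise. Thus in all cases
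\begin{equation}\label{eqn:degree}
v_p(D)=v_p(D_g).
\end{equation}
The stack $\cM'$ is projective, because $\cM_{g,\beta}$ is a quotient stack with projective coarse space \cite{GP,Kresch}. We give it the obstruction theory of the derived fibre product. Then $\pi_*[\cM']^{\vir}=D\,\bGW_{g,\beta}$. An automorphism of a point of $\cM'$ acts trivially on $H^1(C,\cO_C)$, and for $g\ge2$ it acts trivially on the stable model of $C$.

Following Costello \cite{Costello}, let $\fM_{g,\beta}$ be the smooth Artin stack of prestable curves whose components are labelled by effective classes or zero, with sum $\beta$, such that the components with label zero are stable. The obstruction theory of $\cM_{g,\beta}$ relative to $\fM_{g,\beta}$ is given by $R\Gamma(C,f^*T_X)$.

Let $Z$ be a fixed locus of $\cM'$. At a point $(C,f,P)$ of $Z$, the map $f$ descends to the nodal curve $C/P$, which again has genus $g$. So $Z$ maps to a connected component $\fZ$ of the smooth stack of pairs $(C,P)$ with a labelling of $C/P$ that makes $C$ stable. Let $\bar C$ be the stabilization of the labelled curve $C/P$, and let $\bar\beta$ be the sum of its labels. Let $\Gamma$ be the dual graph of $\bar C$ at a general point of $\fZ$, with genera $g_v$, valences $n_v$ and labels $\beta_v$. Let $\cM_\Gamma$ be the fibre product of the spaces $\M_{g_v,n_v}(X,\beta_v)$ along the edges of $\Gamma$. It has
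\begin{equation}\label{eqn:graph}
\vdim\cM_\Gamma=d(\bar\beta)-\#\{\text{edges of }\Gamma\}.
\end{equation}

\begin{lemma}\label{lemma_quotient}
The classes $\cO_Z^{\vir}$ and $[Z]^{\vir}$ are Gysin pull-backs of the corresponding classes along the map $\varphi:Z\to\cM_{g,\bar\beta}$ defined by $\bar C$. On a finite \'etale cover of $Z$, this map lifts to $\cM_\Gamma$, and the virtual class is the Gysin pull-back of $[\cM_\Gamma]^{\vir}$. For a closed subset $V\subset\cM_{g,\bar\beta}$, we have
\[
\dim\pi(\varphi^{-1}V)\le\dim\pi(V).
\]
If $\pi(\varphi(x))\in N_p$, then $\pi(x)\in N_p$.
\end{lemma}

\begin{proof}
An invariant map from $C$ with the prescribed labels is the same as a map $\bar f$ from $\bar C$, and $R\Gamma(C,f^*T_X)^P=R\Gamma(\bar C,\bar f^*T_X)$. So $Z$ is a component of the base change of $\cM_{g,\bar\beta}$ along $\fZ\to\fM_{g,\bar\beta}$, followed for $g\geq1$ by $\widetilde B\to B$, and it carries the induced obstruction theory. Both maps are morphisms of smooth stacks, and virtual classes commute with their Gysin maps \cite{Manolache,Qu}. The nodes of the general $\bar C$ persist over $\fZ$. Ordering their branches gives the finite \'etale cover, to which the same argument applies.

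The cycles $\pi(x)\ge\pi(\varphi(x))$ have the same support, and only finitely many effective cycles of class $\beta$ have a given support. This proves the last two statements.
\end{proof}

\begin{definition}
An irreducible component of $C$ is \emph{moving} if $P$ does not fix it pointwise. The fixed locus $Z$ is \emph{negative} if the general curve of $\fZ$ has a moving component on which $-K_X$ has negative degree.
\end{definition}

The map $C\to C/P$ has degree at least $p$ over the image of a moving component, and degree one over the other components.

\begin{lemma}\label{lemma_negative}
If $Z$ is negative, then $[Z]^{\vir}$ and $e\,\cO_Z^{\vir}$ vanish over $U$.
\end{lemma}

\begin{proof}
Let $v$ be the vertex of $\Gamma$ given by a moving component of negative degree. Then $g_v\le1$ and $-K_X\cdot\beta_v<0$. If $g_v=0$ and $\beta_v$ is bad, then $Z$ lies over $N_p$. Otherwise $\cM_{g_v,\beta_v}$ has negative virtual dimension. In that case $[\M_{g_v,n_v}(X,\beta_v)]^{\vir}=0$, so $[\cM_\Gamma]^{\vir}=0$ and $[Z]^{\vir}=0$.

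In a family, if $P$ fixes a component of a special fibre pointwise, then it acts trivially near a general point of that component. So moving components specialize to unions of moving components, and every curve of $\fZ$ has a moving component of negative degree. This component is also moving for any larger group. By \eqref{eqn:iterate}, each $p$-stratum of $Z$ is therefore finite \'etale over a negative fixed locus, and its virtual class vanishes over $U$. The second statement follows from \eqref{eqn:Kawasaki} and the injectivity of $\tau$.
\end{proof}

\begin{lemma}\label{lemma_dimension}
Suppose that $Z$ is not negative and $P\neq1$.
\begin{enumerate}
\item $d(\bar\beta)\le d$.
\item If $g=0$, then $\beta-\bar\beta$ is effective and nonzero.
\item If $g\ge1$, then $\vdim Z\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The class $\beta-\bar\beta$ is a combination, with positive coefficients, of the labels of the images of the moving components.

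(2) Otherwise all moving components are contracted by $f$. The leaves of the dual tree of $C$ are not contracted, so $P$ acts trivially on the tree. A contracted component then has three fixed nodes and is not moving. Hence $P=1$.

(3) Let $(C,P)$ be general in $\fZ$, and call the smallest connected subcurve of genus $g$ the core. If the core is a smooth curve of genus one, then $P$ acts on it by translations. If it is a cycle of rational curves, then $P$ preserves its orientation. If $g\ge2$, then each component of the core is either fixed pointwise or belongs to a chain of rational curves whose nodes are fixed. Consequently no element of $P$ exchanges the branches of a node, and each component of the core is unramified over its image away from the nodes. On a component outside the core, the stabilizer fixes the node leading to the core. It therefore acts through a cyclic group, with at most one further ramification point.

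Let $\epsilon$ be the number of nodes of $C/P$, and let $b$ be the number of branch points among its smooth points. Each component outside the core has its own node leading to the core, so $b\le\epsilon$. Near its general point, $\fZ$ has the dimension of the stack of quotient curves with these $\epsilon$ nodes and $b$ marked points, which is $3g-3+b-\epsilon$. Thus
\[
\vdim Z=\dim\fZ+m(1-g)-K_X\cdot\bar\beta\le d(\bar\beta)\le d.\qedhere
\]
\end{proof}

\subsection{Relations between GW and QK}\label{sec:3.2}
Our substitute for the quantum $K$-invariant is the class
\[
\bQK_{g,\beta}:=\tau_d\big(\pi_*(e\,\cO^{\vir}_{\cM'})\big)\in A_d(\Ch_{g,\beta})_\QQ .
\]

\begin{proposition}\label{prop_integral}
Over $U$, the class $e\,\cO^{\vir}_{\cM'}$ is a $\Zp$-linear combination of sheaves whose supports have images of dimension at most $d$ in $U$. In particular, $\bQK_{g,\beta}$ is $p$-integral on $U$.
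\end{proposition}

\begin{proof}
Such combinations are preserved by multiplication by $K^0\otimes\Zp$. By Proposition~\ref{prop_decomposition}, it is enough to prove the first statement for $e\,\cO_Z^{\vir}$ when $\vdim Z>d$. By Lemma~\ref{lemma_negative}, we may assume that $Z$ is not negative. For $g\ge1$, there is no such $Z$, by Lemma~\ref{lemma_dimension}(3).

For $g=0$, we use induction on the degree of $\beta$ with respect to an ample divisor. Lemma~\ref{lemma_quotient} and \eqref{eqn:e} give
\[
e\,\cO_Z^{\vir}=e\,\varphi^!\big(e\,\cO^{\vir}_{\cM_{0,\bar\beta}}\big).
\]
By Lemma~\ref{lemma_dimension}, the induction hypothesis applies to $\bar\beta$, and $d(\bar\beta)\le d$. The map $\varphi^!$ sends a sheaf supported on $V$ to an integral class supported on $\varphi^{-1}V$. We conclude by the last two statements of Lemma~\ref{lemma_quotient}.
\end{proof}

In the next proposition, we regard $\bGW_g=(\bGW_{g,\beta})_\beta$ and $\bQK_g$ as formal series, and we write $x$ for the operator $[p]_*$.

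\begin{proposition}\label{prop_relation}
The following identities hold away from $N_p$.
\begin{enumerate}
\item If $g\ge2$ or $K_X\cdot\beta\ne0$, then $\bQK_{g,\beta}=D\,\bGW_{g,\beta}$.
\item In the classes with $K_X\cdot\beta=0$,
\[
\bQK_1=24\,\frac{1-x/p}{1-px}\,\bGW_1 .
\]
\item In the classes with $K_X\cdot\beta=0$,
\[
\bQK_0=w(x)\,(1-x/p^3)\,\bGW_0
\]
for a series $w\in1+x\Zp[\![x]\!]$ that depends only on $m$ and $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
The class $\bQK_{g,\beta}$ is the $d$-dimensional part of the push-forward of the terms of \eqref{eqn:Kawasaki} that belong to $p$-strata. The identity automorphism contributes $D\,\bGW_{g,\beta}$.

Any other $p$-stratum, with automorphism $h$, is finite \'etale over a fixed locus $Z$ with $P=\langle h\rangle\ne1$. By Lemma~\ref{lemma_negative}, we may assume that $Z$ is not negative. Choose a cycle representing $[\cM_\Gamma]^{\vir}$. By Lemma~\ref{lemma_quotient}, the contribution of the stratum is supported on a subset of $\Ch_{g,\beta}$ of dimension at most $\vdim\cM_\Gamma$. By \eqref{eqn:graph} and Lemma~\ref{lemma_dimension}(1), it vanishes unless
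\begin{equation}\label{eqn:pure}
\Gamma\text{ has no edges}\qquad\text{and}\qquad K_X\cdot\bar\beta=K_X\cdot\beta .
\end{equation}

Assume \eqref{eqn:pure}. The general $C/P$ then consists of a smooth curve of genus $g$ with label $\bar\beta$, together with rational trees with label zero. Let $r=p^k$ be the degree of $C$ over that smooth curve. Then $\beta=r\bar\beta$, and $\pi=[r]\circ\pi\circ\varphi$ on $Z$. If $r=1$ or $g\ge1$, the preimage of the smooth curve has a single component, of genus $g$, and by stability it is all of $C$. Since $h\neq1$, this forces $g=1$ and $r>1$. Hence in every case $g\le1$ and $r>1$, and \eqref{eqn:pure} gives $K_X\cdot\beta=0$. This proves (1).

(2) Here $h$ is a translation of order $r$ on the general curve. The corresponding strata of $I\cM_{1,\beta}$ parametrize connected admissible $\ZZ/r$-covers without branch points. They form the part of $\M_{1,0}(X\times B(\ZZ/r),\bar\beta)$ with surjective monodromy. There are $r^2(1-p^{-2})$ surjections $\ZZ^2\to\ZZ/r$, and each cover has $r$ automorphisms. So the virtual degree over $\cM_{1,\bar\beta}$ is $r(1-p^{-2})$; see \cite{JK}.

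Every nontrivial eigenspace of the virtual tangent bundle has rank zero. For the deformations of $C$ and for $R\Gamma(C,\cO_C)$, this can be checked on a smooth curve. For $R\Gamma(C,f^*T_X)$, it then follows from Riemann--Roch and $K_X\cdot\bar\beta=0$. The integrand in \eqref{eqn:Kawasaki} therefore has constant term $1$. These strata have virtual dimension $d$, and passing to $\cM'$ multiplies their contribution by $24$. Finally,
\[
1+\sum_{k\ge1}p^k(1-p^{-2})x^k=\frac{1-x/p}{1-px}.
\]

(3) If $m<3$, then $d<0$ and both sides vanish, so let $m\ge3$. Fix $r=p^k$ and $\bar\beta$. Let $\fZ_r$ be the union of those components of the stack of labelled pairs $(C,h)$ for which $h$ has $p$-power order, $\Gamma$ has no edges, and the degree is $r$. The morphism $\fZ_r\to\fM_{0,\bar\beta}$ is pulled back from the analogous morphism in which the labels are replaced by their degrees with respect to an ample divisor, say with sum $\delta$. It is proper and of Deligne--Mumford type. Indeed, after the smooth surjective base change $\M_{0,0}(\PP^1,\delta)\to\fM_{0,\delta}$, the source becomes a union of components of $I\M_{0,0}(\PP^1,r\delta)$.

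Let $\mathfrak B$ be the stack of curves $\bar C\in\fM_{0,\bar\beta}$ with a vector bundle of rank $m$ and total degree zero. It is smooth over $\fM_{0,\bar\beta}$. It is connected, because its dense open part where $\bar C\cong\PP^1$ is connected. The bundle $\bar f^*T_X$ defines a map $\cM_{0,\bar\beta}\to\mathfrak B$, and our strata are obtained by base change from
\[
\varphi:\fZ_r\times_{\fM_{0,\bar\beta}}\mathfrak B\longrightarrow\mathfrak B .
\]
The virtual tangent bundle of $\cM_{0,\beta}$, with its $h$-action, is built from the deformations of $C$ and the cohomology of the pull-back of the bundle to $C$. So the integrand $\alpha$ of \eqref{eqn:Kawasaki} is defined on the source of $\varphi$.

The total contribution of the strata is thus obtained by applying the operational class $\varphi_*(\alpha\cap\varphi^!(-))$ on $\mathfrak B$ to $[\cM_{0,\bar\beta}]^{\vir}$, and then applying $[r]_*\pi_*$. Only the part of degree zero matters, since $d(\bar\beta)=d$. This part is a locally constant function on $\mathfrak B$, hence a constant $c_k$. We may evaluate it at $(\PP^1,\cO^{\oplus m})$, where the fibre of $\varphi$ does not depend on the label. So $c_k$ depends only on $m$, $p$ and $k$, and
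\[
\bQK_0=\Big(1+\sum_{k\ge1}c_kx^k\Big)\bGW_0 .
\]

Define $w=\sum_k w_kx^k$ by $(1-x/p^3)\,w=1+\sum_{k\geq1} c_kx^k$. We show that $w_k\in\Zp$ by looking at one example. Let
\[
X=\PP_{\PP^1}\big(\cO(-1)^{\oplus2}\oplus\cO\big)\times\PP^{m-3},
\]
and let $\ell$ be the class of the zero section of $\cO(-1)^{\oplus 2}$. Here $-K_X$ is nef, so $N_p=\emptyset$. The variety $\Ch_{0,r\ell}$ is a bijective image of $\PP^{m-3}$, and $A_d(\Ch_{0,r\ell})$ is freely generated by its fundamental class. By the Aspinwall--Morrison formula \cite{Voisin}, $\bGW_{0,r\ell}=r^{-3}[\Ch_{0,r\ell}]$. Therefore
\[
\bQK_{0,p^k\ell}=w_k\,[\Ch_{0,p^k\ell}],
\]
and Proposition~\ref{prop_integral} gives $w_k\in\Zp$.
\end{proof}

\subsection{Conclusion of the proof}
The maps $[r]$ preserve the loci $N_p$. Hence the operators $[r]_*$ preserve the property of being $p$-integral away from $N_p$.

If $g\ge2$ or $K_X\cdot\beta\neq0$, the first statement of Theorem~\ref{Theorem} follows from Propositions~\ref{prop_integral} and~\ref{prop_relation}(1) together with \eqref{eqn:degree}. In the remaining cases, the series $w$ and $1-px$ are invertible in $\Zp[\![x]\!]$. So $(1-x/p^3)\bGW_0$ and $24(1-x/p)\bGW_1$ are $p$-integral away from $N_p$. Inverting \eqref{eqn:def} gives
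\[
\bGV_0=\prod_{l}\Big(1-\frac{[l]_*}{l^3}\Big)\bGW_0,\qquad
\bGV_1=\prod_{l}(1-[l]_*)\Big(1-\frac{[l]_*}{l}\Big)\bGW_1,
\]
where $l$ runs over the primes. All the factors not yet accounted for have coefficients in $\Zp$, which proves the first statement. If $X$ is semi-positive, then every $N_p$ is empty, and a class that is $p$-integral for all $p$ is integral. This proves Theorem~\ref{Theorem}.

\begin{proof}[Proof of Corollary~\ref{Corollary}]
The generic point of a subvariety $V\subset\Ch_{g,\beta}$ defines a $1$-cycle $z_V$ with integer coefficients on $X_{\CC(V)}$. Let $u_n[V]$ be the push-forward to $X^n$ of the closure of $z_V\times\dots\times z_V$ in $V\times X^n$. In characteristic zero, the cycles parametrized by the Chow variety form a family that is compatible with specialization \cite[I.3--I.4]{Kollar}. Hence $u_n$ respects rational equivalence and defines a map
\[
u_n:A_*(\Ch_{g,\beta})\longrightarrow A_{*+n}(X^n),\qquad u_n\circ[r]_*=r^nu_n .
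\]
The virtual class of $\M_{g,n}(X,\beta)$ is the flat pull-back of that of $\cM_{g,\beta}$, so
\[
u_n(\bGW_{g,\beta})=\ev_*[\M_{g,n}(X,\beta)]^{\vir}.
\]
It follows that $\GV_{g,\beta}(\gamma_1,\dots,\gamma_n)$ is the integral of $\gamma_1\times\dots\times\gamma_n$ over $u_n(\bGV_{g,\beta})$. If no bad class $\beta'$ makes $\beta-p\beta'$ effective or zero, then $N_p=\emptyset$. Both parts now follow from Theorem~\ref{Theorem}.
\end{proof}

\section{Sharpness}\label{sec:examples}

\subsection{The locus $N_p$}
Let $X$ be the bundle of lines in $\cO(-1)^{\oplus3}\oplus\cO^{\oplus(p-1)}$ over $\PP^1$, so that $m=p+2$. Its toric divisors have classes $\eta$ (twice), $\xi-\eta$ (three times) and $\xi$ ($p-1$ times), where $\eta$ and $\xi$ span the nef cone. Let $\beta_1,\beta_2$ be the basis dual to $\eta,\xi$. Then $-K_X\cdot\beta_1=-1$, so $\beta_1$ is bad, and $\beta_2$ is the class of a line in a fibre. Put $\beta=p\beta_1+\beta_2$. It has $-K_X\cdot\beta=2$.

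\begin{proposition}
The number $\GV_{0,\beta}(\pt)=\GW_{0,\beta}(\pt)$ has $p$-adic valuation $-2$. For $p=2$ it equals $1/4$.
\end{proposition}

\begin{proof}
Consider the series
\[
I=\sum_{a,b\ge0}\frac{q^{a\beta_1+b\beta_2}}{\prod_{k=1}^a(\eta+kz)^2\prod_{k=1}^b(\xi+kz)^{p-1}}\cdot
\frac{\prod_{k\le0}(\xi-\eta+kz)^3}{\prod_{k\le b-a}(\xi-\eta+kz)^3},
\]
and let $t(z)$ be the part of $zI-z$ that is polynomial in $z$. By the toric mirror theorem \cite{CCIT}, the $H^0$-component of the coefficient of $z^{-1}$ in $zI$ is
\[
\sum_{n,\beta'}\frac{q^{\beta'}}{n!}\big\langle\pt,t(-\psi),\dots,t(-\psi)\big\rangle_{0,n+1,\beta'} .
\]
Its $q^\beta$-coefficient is zero, because that term of $I$ is divisible by $\xi-\eta$. By homogeneity, the only terms of $t$ that contribute to this coefficient are $t_aq^{a\beta_1}$ with $2\le a\le p$. In particular $n<p$.

For $a<p$, the polynomial $t_a$ is $p$-integral. Genus zero stable maps of class $a\beta_1+\beta_2$ with $a<p$ have no automorphism of order $p$, since they cannot cover a curve $p$ times. Their descendant invariants are therefore $p$-integral, as one sees by pulling back to the cover of Lemma~\ref{lemma_Sylow}. Hence
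\[
\GW_{0,\beta}(\pt)\equiv-\big\langle\pt,t_p(-\psi)\big\rangle_{0,2,\beta_2}\pmod{\Zp},
\]
with equality for $p=2$. The right side is an integral over the blow-up of a fibre $\PP^{p+1}$ at a point, on which $\eta=0$ and $\psi=-\xi$. It equals $-(p!)^{-2}$ times the sum of the coefficients of $1,y,\dots,y^{p-2}$ in
\[
\prod_{k=1}^{p-1}(y-k)^3\equiv(y^{p-1}-1)^3\pmod p .
\]
This sum is $-1$ modulo $p$, and it equals $-1$ for $p=2$.
\end{proof}

\subsection{The factor $D_g$}
Let $X$ be the product of $\PP^1$ with the blow-up of $\PP^2$ at a point, and let $\beta$ be the class of the exceptional curve. Then $X$ is Fano and $\Ch_{g,\beta}=\PP^1$. By Pandharipande's formula for degenerate contributions \cite{Pand},
\[
\sum_{g\ge0}\bGV_{g,\beta}\,\lambda^{2g}=\frac{\lambda/2}{\sin(\lambda/2)}\,[\PP^1]
=\Big(1+\frac{\lambda^2}{24}+\frac{7\lambda^4}{5760}+\cdots\Big)[\PP^1].
\]
So $D_1$ and $D_2$ cannot be lowered. For $g\ge1$, the coefficient of $\lambda^{2g}$ is $(1-2^{1-2g})|B_{2g}|/(2g)!$, where $B_{2g}$ is the Bernoulli number. Its $2$-adic valuation is
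\[
-2g-v_2((2g)!)=-v_2(D_g).
\]

\end{document}
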